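# Catoni's Gram matrix bound in polynomial time, and a Bai–Yin bound under four moments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Catoni showed that the Gram matrix of a $d$-dimensional vector with kurtosis $\kappa$ can be estimated with relative error $O(\sqrt{\kappa(d+\log(1/\delta))/n})$ and confidence $1-\delta$. His estimator takes exponential time. We obtain the same error, under the same assumption and with the same order of sample size, in polynomial time whenever $\log(1/\delta)\le d^{1/2-\varepsilon}$. A low-degree lower bound indicates that the exponent $1/2$ is optimal. The proof rests on a logarithm-free bound for the empirical Gram matrix under $p\in(2,4]$ moments. Its case $p=4$ answers an open question recorded by Abdalla and Zhivotovskiy.

## 1. Introduction

Let $X_1,\dots,X_n$ be independent copies of $X\in\mathbb R^d$. Put $G=\mathbb EXX^\top$ and $\ell=\log(e/\delta)$, where $0<\delta<1$. We write $|\cdot|$ for Euclidean norm or cardinality, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_F$ for the Frobenius norm. An estimate $\widehat G$ has *relative error* at most $\eta$ if $-\eta G\preceq \widehat G-G\preceq\eta G$.

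Catoni assumes that, for a known $\kappa\ge1$,
$$\mathbb E\langle X,u\rangle^4\le\kappa\,(u^\top Gu)^2\qquad\text{for all }u. \tag{K}$$
His main theorem [1, Propositions 1.1–1.2] gives, for $n\ge C\kappa(d+\ell)$, an estimator whose relative error is at most
$$C\sqrt{\kappa(d+\ell)/n} \tag{1}$$
with probability $1-\delta$. The estimator is computed on an exponentially large net of the sphere.

### Best previous results

**Statistical rates.** The rate (1) is optimal. After the work in [2, 3], Abdalla and Zhivotovskiy [4] and Oliveira and Rico [5] obtained its optimal dimension-free form, which also tolerates adversarial contamination. Oliveira, Rico and Thompson [6] extended this to tensors and to fewer moments. None of these estimators is known to be computable in polynomial time.

**Polynomial time.**

- Under (K), Ostrovskii and Rudi [7] obtain relative error of order $\sqrt{\kappa d\log(d/\delta)/n}$. Here dimension and confidence multiply.
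- Cherapanamjeri et al. [8] obtain operator-norm error $\widetilde O(d^{3/4}/\sqrt n)$ at $\delta=2^{-d}$ when $\|G\|=O(1)$. They assume a sum-of-squares certificate for eighth moments, and ask whether there is a real trade-off between efficiency and error at small $\delta$.
- For $\eta$-contaminated data, [9] treats Gaussian and sub-Gaussian laws. Hopkins and Tiegel [10] obtain relative error $O(d^{1/4}\sqrt\eta)$ from $d^{O(1)}$ points with bounded *empirical* kurtosis.

To my knowledge, no polynomial-time estimator was known to attain (1) under (K) alone, even for constant $\delta$.

**The empirical matrix** $\overline G=\frac1n\sum_i X_iX_i^\top$. For isotropic vectors with bounded marginal moments of order $p\in(2,4]$, Tikhomirov [11] bounds $\|\overline G-I\|$, with high probability, by a constant times
$$\frac1n\max_i|X_i|^2+(d/n)^{1-2/p}\log^4(en/d).$$
For $p>4$ the second term is $\sqrt{d/n}$, and [4, Theorem 2] gives a dimension-free version for norm-truncated vectors. The remark following that theorem calls the case $p=4$ a well-known open problem, even for $G=I$, and traces it to Vershynin [12].

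### New results

**Theorem 1.** Fix $\varepsilon\in(0,1]$ and put $D=d+(\ell\sqrt d)^{1+\varepsilon}$. There is a randomized estimator, depending on $\kappa,\delta,\varepsilon$ and running in time $(nd)^{O(1/\varepsilon)}$, with the following property. If (K) holds and $n\ge C_\varepsilon\kappa D$, then with probability at least $1-\delta$ its relative error is at most
$$C_\varepsilon\sqrt{\kappa D/n}.$$
In particular, if $\ell\le d^{1/2-\varepsilon}$, then $D\le2d$ and the estimator attains Catoni's rate (1).

There is no logarithmic factor and no dependence on the condition number of $G$. At $\ell=d^{1/2-\varepsilon}$, the error is smaller than that of [7] by a factor of order $d^{1/4-\varepsilon/2}$. Catoni's reductions [1, Sections 3–4] transfer the theorem to covariance estimation and to least squares with unknown design.

For $r\ge1$, say that $X$ satisfies $M_p(\sigma,r)$ if
$$\sup_{|u|=1}\mathbb E|\langle X,u\rangle|^p\le\sigma^p,\qquad \mathbb E|X|^p\le\sigma^pr^{p/2}.$$
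By Minkowski's inequality, the first condition implies the second with $r=d$. In the same way, (K) implies $M_4(\sigma,r)$ with $\sigma^2=\sqrt\kappa\|G\|$ and $r=\operatorname{tr}G/\|G\|$.

**Theorem 2.** Given $\sigma,r,\delta$ and $\varepsilon\in(0,1]$, a deterministic algorithm running in time $(nd)^{O(1/\varepsilon)}$ returns $\widehat G\succeq0$ such that, under $M_4(\sigma,r)$, with probability at least $1-\delta$,
$$\|\widehat G-G\|\le C_\varepsilon\sigma^2\sqrt{\frac{r+(\ell\sqrt r)^{1+\varepsilon}}n}.$$

**Theorem 3.** If $2<p\le4$ and $M_p(\sigma,r)$ holds, then for every $n$,
$$\mathbb E\|\overline G-G\|\le C_p\Big(\frac{\mathbb E\max_i|X_i|^2}{n}+\sigma^2(r/n)^{1-2/p}\Big).$$

This removes Tikhomirov's logarithm, in expectation, and is dimension-free. For $p=4$ and vectors truncated at $|X|^2\le\sigma^2\sqrt{nr}$, it gives $C\sigma^2\sqrt{r/n}$. That solves the problem stated in [4].

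**Theorem 4.** Fix $\varepsilon\in(0,1/2)$. Let $n=\lceil d^{1+\varepsilon/3}\rceil$, $\delta=\exp(-d^{1/2+\varepsilon})$ and $\mathbb P_0=N(0,I_d)^{\otimes n}$. There is a law $\mathbb P_1$ on samples such that, as $d\to\infty$:

1. Suppose an estimator has relative error at most $1/10$ with probability $1-\delta$ for every law satisfying (K) with $\kappa=4$. Then the test $\lambda_{\min}(\widehat G)<0.8$ distinguishes $\mathbb P_1$ from $\mathbb P_0$ with error probability $o(1)$.
2. Uniformly over polynomials $f$ of degree at most $d^{\varepsilon/7}$, we have $|\mathbb E_1f-\mathbb E_0f|\le o(1)\sqrt{\operatorname{Var}_0f}$.

**Scope.** For $\ell\gg\sqrt d$, Theorem 1 gives a larger error than Catoni's exponential-time estimator. Theorem 4 is low-degree evidence that some loss is necessary, since (1) is $o(1)$ for its parameters. It is not an unconditional hardness result. We do not treat adversarial contamination or optimize constants.

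**Conventions.** We use exact real arithmetic. Eigendecompositions, linear programs and approximately solved semidefinite programs count as polynomial-time steps. We often use the Chernoff bound in the following form: a sum of independent $[0,1]$-valued variables with total mean at most $\mu$ exceeds $2\mu+y$ with probability at most $e^{-y}$.

Sections 2 and 3 prove Theorem 3. They also show that, after norm truncation, only $O(\ell)$ points can spoil the empirical matrix. Section 4 removes the effect of those points efficiently, and Section 5 converts operator-norm error into relative error.

## 2. Sums over small subsets

In Sections 2 and 3, $2<p\le4$ and $X$ satisfies $M_p(1,m)$ for an integer $m\ge1$. Put
$$\lambda=m(n/m)^{2/p},\qquad \rho_i=\min\{1,|X_i|/\sqrt\lambda\}.$$
Then $\sum_i\mathbb E\rho_i^p\le m$.

**Proposition 5.** Let $K\ge1$. With probability at least $1-CK^{-p/2}$, for all $w\in[0,1]^n$ and all $S\subset[n]$ with $|S|\le m$,
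$$\Big\|\sum_{i\in S}w_iX_iX_i^\top\Big\|\le C_p\Big(K\lambda+\max_iw_i|X_i|^2\Big).$$

Like [11], the proof colors the sample and sparsifies an extremal vector by random sampling, as in Maurey's empirical method. Two changes remove the logarithms. We sample points in proportion to their norms, and we bound the increments of the sparse norm one point at a time.

**Lemma 6.** Let $V$ be a fixed subspace of dimension at most $t$, and consider at most $n$ independent copies of $X$. The probability that some unit $v\in V$ has $|\langle v,X_j\rangle|>b$ for $t$ indices $j$ is at most $(16en/(tb^p))^t$.

*Proof.* Homogeneous polynomials of degree $t$ on $V$ form a space of dimension $N\le4^t$. Take an orthonormal basis $(f_i)$ with respect to the uniform probability measure on the unit sphere of $V$. The function $\sum_i f_i^2$ is orthogonally invariant, so it equals $N$ on the sphere. By Cauchy–Schwarz, every $f$ in this space satisfies $\sup f^2\le4^t\int f^2$. Hence $\sup|f|^p\le16^t\int|f|^p$.

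For $f(v)=\prod_{j\in J}\langle v,X_j\rangle$ with $|J|=t$, independence gives $\mathbb E\sup|f|^p\le16^t$. Apply Markov's inequality and sum over the at most $(en/t)^t$ sets $J$. ∎

*Proof of Proposition 5.* Put $\alpha=(p-2)/4$, $\gamma=(p-2)/(2p)$ and $t_0=\lceil1/\alpha\rceil\ge2$. The claim is trivial if $m<t_0$, so assume $m\ge t_0$. Define $b_t$ by $b_t^p=(n/t)(m/t)^\alpha$. Then
$$b_t^2=\frac\lambda m\Big(\frac mt\Big)^{1-\gamma},\qquad\sum_{t\le s}b_t^2\le\frac{sb_s^2}\gamma. \tag{2}$$
For $T\subset[n]$, let $c(T)=\sum_{i\in T}\log(e/\rho_i)$. Note that $c(T)\ge|T|$.

**Step 1: two events.**

- **(A)** For each $i$ with $X_i\ne0$ and each $t_0\le t\le m$, fewer than $t$ indices $j\ne i$ have $\langle X_i,X_j\rangle^2>K|X_i|^2b_t^2/\rho_i$.
- **(B)** For each $1\le t\le m$, each $T$ with $c(T)\le\alpha t$, and each $v\in\operatorname{span}\{X_i:i\in T\}$, fewer than $t$ indices $j\notin T$ have $\langle v,X_j\rangle^2>Kb_t^2|v|^2$.

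Let $z=16eK^{-p/2}$. Condition on $X_i$ and apply Lemma 6. For a given $t\ge t_0$, (A) fails with probability at most
$$\sum_i\mathbb E\big(z\rho_i^{p/2}(t/m)^\alpha\big)^t\le z^t\frac tm\sum_i\mathbb E\rho_i^p\le tz^t.$$

For (B), use the inequality
$$\mathbf 1\{c(T)\le\alpha t\}\le e^{p\alpha t}(m/t)^{\alpha t}\prod_{i\in T}\frac{t\rho_i^p}m.$$
Summing over $T$, the expected number of sets with $c(T)\le\alpha t$ is at most
$$e^{2t}(m/t)^{\alpha t}\prod_i\Big(1+\frac tm\mathbb E\rho_i^p\Big)\le e^{3t}(m/t)^{\alpha t}.$$
Given $(X_i)_{i\in T}$, Lemma 6 bounds the failure probability for such a set by $z^t(t/m)^{\alpha t}$. So for a given $t$, (B) fails with probability at most $(e^3z)^t$.

Summing over $t$, both events hold with probability at least $1-CK^{-p/2}$. (If $e^3z>1/2$, this is trivial for large $C$.) Assume from now on that both hold.

**Step 2: coloring.** Join each $i$ to the $t_0-1$ indices $j\ne i$ with the largest $|\langle X_i,X_j\rangle|$, or to all other indices if there are fewer. Every subgraph has a vertex of degree at most $2t_0-2$. Hence the graph has a proper coloring with $2t_0-1$ colors, and it suffices to treat subsets of one color class $W$.

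Fix $w$. Put $Y_i=\sqrt{w_i}X_i$ and $L=\max\{\lambda,\max_i|Y_i|^2\}$, so that $|Y_i|^2\le L\rho_i^2$. Suppose $i\in S\subset W$ and $|S|=s\le m$. The set $S$ avoids the $t_0-1$ indices chosen by $i$. Since $b_t$ is decreasing, (A) and (2) give
$$\sum_{j\in S\setminus\{i\}}\langle Y_i,Y_j\rangle^2\le KL\rho_i\,sb_s^2/\gamma. \tag{3}$$

**Step 3: increments.** Let $\Lambda_s$ be the maximum of $\|\sum_{i\in S}Y_iY_i^\top\|$ over $S\subset W$ with $|S|\le s$. Let $\eta=\alpha/8$. We claim that, for $1\le s\le m$,
$$\Lambda_s\ge L/\eta\quad\Longrightarrow\quad\Lambda_s-\Lambda_{s-1}\le256Kb_s^2/\gamma. \tag{4}$$
Summing (4) and using (2) gives $\Lambda_m\le L/\eta+256K\lambda/\gamma^2$, which proves the proposition.

To prove (4), write $\Lambda=\Lambda_s$ and $\Delta=\Lambda_s-\Lambda_{s-1}$, and assume $\Delta>0$. A maximizing set $S$ then has exactly $s$ elements. Let $u$ be a corresponding top unit eigenvector, and put $a_i=\langle u,Y_i\rangle$. With all sums taken over $S$,
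$$\sum_i a_i^2=\Lambda,\qquad u=\Lambda^{-1}\sum_i a_iY_i,\qquad a_j^2\ge\Delta\quad(j\in S).$$
The last inequality holds because $\Lambda_{s-1}\ge\Lambda-a_j^2$. In particular, $\rho_j>0$ on $S$.

Let $\xi_i$, $i\in S$, be independent Bernoulli variables with means $\pi_i=\eta\rho_i$. Define
$$T=\{i:\xi_i=1\},\qquad v=\frac1\Lambda\sum_i\frac{\xi_i}{\pi_i}a_iY_i,\qquad e_j=\frac1\Lambda\sum_{i\ne j}\Big(\frac{\xi_i}{\pi_i}-1\Big)a_i\langle Y_i,Y_j\rangle.$$
Using $\rho\log(e/\rho)\le1$, the bound $L\le\eta\Lambda$, and (3), we get
$$\mathbb E_\xi c(T)\le\eta s,\qquad\mathbb E_\xi|v|^2\le1+\frac L{\eta\Lambda}\le2,\qquad\mathbb E_\xi\sum_je_j^2\le\frac{Ksb_s^2}\gamma.$$
Fix an outcome in which each of the three quantities is at most four times its bound. With $t=\lceil s/2\rceil$, we then have:

- $|T|\le c(T)\le\alpha s/2\le\min\{\alpha t,s/4\}$.
- At most $s/4$ indices $j$ have $e_j^2>16Kb_s^2/\gamma$.
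- Fewer than $s/2$ indices $j\notin T$ have $\langle v,Y_j\rangle^2>16Kb_s^2$. This follows from (B), $|v|^2\le8$ and $b_t^2\le2b_s^2$.

Some $j\in S$ lies outside all three sets. Since $j\notin T$,
$$\langle v,Y_j\rangle-e_j=\Lambda^{-1}\sum_{i\ne j}a_i\langle Y_i,Y_j\rangle=a_j\big(1-|Y_j|^2/\Lambda\big).$$
As $|Y_j|^2/\Lambda\le\eta\le1/2$, we obtain $|a_j|\le16\sqrt{K/\gamma}\,b_s$. Together with $\Delta\le a_j^2$, this proves (4). ∎

## 3. The empirical matrix

Put $Q=\lambda/m$, so that $Q^{p/2}=n/m$. For a unit vector $u$, let $B_u=\{i:\langle X_i,u\rangle^2>Q/4\}$. The next lemma uses the double Gaussian perturbation of [2] and a counting argument as in [5].

**Lemma 7.** With probability at least $1-4e^{-m}$, for every unit $u$,
$$|B_u|\le Cm,\qquad\Big|\sum_{i\notin B_u}\langle X_i,u\rangle^2-n\,u^\top Gu\Big|\le C\lambda.$$

*Proof.* We use the PAC-Bayes inequality [1, Appendix A]. For a bounded measurable $f$ and a fixed probability measure $\mu_0$, with probability at least $1-e^{-m}$, every probability measure $\mu$ satisfies
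$$\sum_i\int f(\cdot,X_i)\,d\mu\le n\int\log\mathbb Ee^{f(\cdot,X)}\,d\mu+\mathrm{KL}(\mu\|\mu_0)+m.$$
Let $\mu_u=N(u,I/m)^{\otimes2}$ be the law of a pair $(\theta,\theta')$. For unit $u$, $\mathrm{KL}(\mu_u\|\mu_0)=m$, and
$$\int\mathbb E|\langle\theta,X\rangle\langle\theta',X\rangle|^{p/2}d\mu_u\le\int\mathbb E|\langle\theta,X\rangle|^pd\mu_u\le2^{p-1}(1+3)\le32.$$

First take $f=\mathbf 1\{\langle\theta,x\rangle^2>Q/4\}$. By symmetry, $\int f(\cdot,X_i)\,d\mu_u\ge1/2$ for $i\in B_u$. Also $\log\mathbb Ee^f\le2\mathbb Ef$, and Markov's inequality gives $\int\mathbb Ef\,d\mu_u\le512m/n$. Hence $|B_u|\le Cm$.

Next let $\psi(z)=\max\{-1,\min\{z,1\}\}$, which satisfies $e^{\psi(z)}\le1+z+|z|^{p/2}$. Take $f=\pm\psi(\langle\theta,x\rangle\langle\theta',x\rangle/Q)$, and put
$$F_u(x)=Q\int\psi\big(\langle\theta,x\rangle\langle\theta',x\rangle/Q\big)\,d\mu_u.$$
The PAC-Bayes inequality gives
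$$\Big|\sum_iF_u(X_i)-n\,u^\top Gu\Big|\le34\lambda.$$

The indices in $B_u$ contribute at most $Q|B_u|\le C\lambda$ to this sum. For $i\notin B_u$, put $a=\langle X_i,u\rangle$ and $s=|X_i|/\sqrt m$, and let $g,g'$ be independent standard normals. Then $|(a+sg)(a+sg')|\le Q/2+s^2(g^2+g'^2)$. Therefore
$$|F_u(X_i)-a^2|\le\mathbb E\big(s^2(g^2+g'^2)-Q/2\big)_+\le4s^4/Q.$$
The left side is also at most $2Q$, so it is at most $4Q\rho_i^4\le4Q\rho_i^p$. Finally, $\sum_i\rho_i^p\le3m$ with probability at least $1-e^{-m}$. ∎

*Proof of Theorem 3.* Scale so that $\sigma=1$. For $K\ge1$, take $m=\lceil r+2\log K\rceil$. On the event of Lemma 7, each $B_u$ is a union of a bounded number of sets of size at most $m$. Combining this with Proposition 5, with probability at least $1-CK^{-p/2}$,
$$\|\overline G-G\|\le C_p\Big(\frac{\max_i|X_i|^2}n+K\log(eK)\,(r/n)^{1-2/p}\Big).$$
Since $p/2>1$, integrating this tail bound proves the theorem. ∎

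**Corollary 8.** Let $p=4$, so that $\lambda=\sqrt{nm}$, and let $1\le k\le m$ be an integer. With probability at least $1-8\cdot2^{-k}$, there is a set $O$ with $|O|\le k$ such that, for all $w\in[0,1]^n$,
$$\sum_iw_iX_iX_i^\top\succeq nG-C\lambda\Big(1+\frac1m\sum_i(1-w_i)\Big)I, \tag{5}$$
$$\sum_{i\notin O}w_iX_iX_i^\top\preceq nG+C\Big(\lambda+\max_iw_i|X_i|^2\Big)I. \tag{6}$$

*Proof.* Inequality (5) follows from Lemma 7 by keeping only the terms with $i\notin B_u$, each of which is at most $Q/4$.

For (6), we use Talagrand's two-point inequality [13, Theorem 3.1.1]. It states that if a set $\mathcal A$ has product probability at least $1/2$, then with probability at least $1-4\cdot2^{-k}$ there are $y,y'\in\mathcal A$ such that $X_i\in\{y_i,y_i'\}$ for all but at most $k$ indices.

Let $\mathcal A$ be the closed set of samples satisfying the conclusion of Proposition 5, with $K$ a large constant. Let $O$ be the set of exceptional indices. Its complement splits into a part where the sample agrees with $y$ and a part where it agrees with $y'$. Apply the defining property of $\mathcal A$ with $w$ restricted to each part. This gives the conclusion of Proposition 5, with a doubled constant, for all sets disjoint from $O$. Use that bound on $B_u\setminus O$, and use Lemma 7 outside $B_u$. ∎

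## 4. Proof of Theorem 2

Scale so that $\sigma=1$. Put
$$h=\lceil4/\varepsilon\rceil,\qquad q=8h^2,\qquad k=\lceil\log_2(11h/\delta)\rceil,$$
$$m=\big\lceil\max\{m_0,\ r,\ (k\sqrt r)^{1+\varepsilon}\}\big\rceil,\qquad A=m^{1/h}.$$
Choose $m_0=m_0(h)$ so that $A^{1/4}\ge\max\{q,2\log(em)\}$ for every $m\ge m_0$. Since $1-2/h\ge1/(1+\varepsilon)$,
$$m\ge A^2k\sqrt r. \tag{7}$$

If there are fewer than $h$ observations, output $0$, which suffices because $\|G\|\le1$. Otherwise form $h$ batches of equal size, discarding the remainder. **In this section, $n$ denotes the batch size.** Put
$$\lambda=\sqrt{nm},\qquad R^2=\lambda r/m\le\lambda.$$
It suffices to achieve error $C_h\lambda/n$.

### The algorithm

Call a point *active* if $\lambda/k\le|X_j|^2\le R^2$. Start with an empty family of matrices $\mathcal M_1$. For $i=1,\dots,h$, process batch $i$ as follows.

1. Delete the points with $|X_j|>R$.

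2. A *test* is a nonzero matrix $P$ of one of two forms:
   - $P=M$, with $M\in\mathcal M_i$;
   - $P=X_a^\top M$, with $M\in\mathcal M_i\cup\{I\}$ and $a$ an undeleted active point of this batch, called the *anchor*.

   A test ranks the undeleted active points other than its anchor in decreasing order of the *score* $|PX_j|^2/\|P\|_F^2$. If, for some test and some $t\ge q$, the point of rank $t$ has score greater than $\sqrt{An/t}$, delete the top $t$ points and the anchor, if there is one. Repeat until no such test remains.

3. Let $W_i$ be the set of all surviving points, active or not. Let $\mathcal M_{i+1}$ consist of the matrices $M_T=\sum_{j\in T}X_jX_j^\top$, where $T$ is the set of the top $t$ points of a remaining test and $1\le t\le m$.

Finally, consider weights $w_j\in[0,1]$ with $\sum_{j\in W_i}(1-w_j)\le k$ for each $i$. Put $H_i=\sum_{j\in W_i}w_jX_jX_j^\top$. Choose the weights to minimize $\max_{i<h}\|H_i-H_{i+1}\|$, up to additive error $\lambda$. Output $H_h/n$.

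On every input there are at most $(n+1)^{O(h)}$ tests. The last step is a semidefinite program of polynomial size. This gives the stated running time.

The tests are iterated, trimmed analogues of the partial contractions of the fourth moment tensor used in [10]. Each batch is independent of the matrices it receives, which is why population fourth moments suffice.

### Few points are deleted

**Lemma 9.** With probability at least $1-3he^{-m}$, at most $5m$ points are deleted from each batch.

*Proof.* In one batch, the expected number of points deleted in step 1 is at most $nr^2/R^4=m$. The expected number of active points is at most $nr^2k^2/\lambda^2\le m^2$. Except with probability $2e^{-m}$, these counts are at most $3m$ and $3m^2$ respectively.

Condition on the batches before batch $i$, and suppose each has at most $3m^2$ active points. Each stage multiplies $|\mathcal M|+1$ by at most $m^4$. Hence $|\mathcal M_i|+1\le m^{4h-4}$.

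For fixed $P$, the score is a convex combination of terms $\langle X,u\rangle^2$ with $|u|=1$. Its second moment is therefore at most $1$, and it exceeds $\sqrt{An/t}$ with probability at most $t/(An)$.

A potential deletion $\nu$ consists of a matrix $M$, possibly an anchor, and a set of $t\ge q$ other indices. Let $|\nu|\le t+1$ be the number of indices involved. Let $\mathcal E_\nu$ be the event that the anchor, if any, is active, that $P\ne0$, and that all $t$ scores exceed $\sqrt{An/t}$. This event depends only on the points involved in $\nu$. Since $A\ge e^4$ and $A^{q/2}=m^{4h}$,
$$\sum_\nu e^{|\nu|}\mathbb P(\mathcal E_\nu)\le m^{4h-4}(1+m^2)\sum_{t\ge q}e^{t+1}(e/A)^t\le4e\,m^{-2}\le1.$$

Let $Z$ be the number of points deleted in step 2. The deletions performed involve disjoint sets of points, and events $\mathcal E_\nu$ on disjoint sets are independent. Summing over all disjoint families gives
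$$\mathbb Ee^Z\le\prod_\nu\big(1+e^{|\nu|}\mathbb P(\mathcal E_\nu)\big)\le e.$$
Thus $\mathbb P(Z>2m)\le e^{-m}$. A union bound over the batches finishes the proof. ∎

### A bad direction is amplified from batch to batch

For a unit vector $u$, define
$$\beta_i(u)=\max\Big(\{r^{-1/2}\}\cup\{u^\top Mu/\|M\|_F:M\in\mathcal M_i\}\Big)\in[r^{-1/2},1].$$
The following lemma is deterministic.

**Lemma 10.** Let $u'$ be a unit vector. Let $S\subset W_i$ satisfy $|S|\le k$ and $\langle u',X_j\rangle^2\ge\lambda/k$ for all $j\in S$. Let $w_j\in[0,1]$, and suppose that $\sum_{j\in S}w_jX_jX_j^\top$ has top eigenvalue $\Lambda\ge2q\lambda$, with unit eigenvector $u$. Then
$$\beta_{i+1}(u')\ge A\,\beta_i(u).$$

*Proof.* Put $\beta'=\beta_{i+1}(u')$ and $\Psi=\beta'\lambda/A$. We must show that $\beta_i(u)\le\Psi/\lambda$.

All points of $S$ are active. For a test remaining after step 2, call its anchor and its points of rank less than $q$ *exceptional*. There are at most $q$ of them, and each has score at most $R^2$. Every other point, of rank $t$, has score at most $\sqrt{An/t}$.

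*Frobenius norms.* Let $T$ be a set of $t\le m$ surviving active points. For $a\in T$, the test $X_a^\top$ gives
$$\sum_{j\in T}\langle X_a,X_j\rangle^2\le R^2\big(qR^2+2\sqrt{Anm}\big)\le3\sqrt A\,R^2\lambda.$$
Summing over $a\in T$ yields
$$\|M_T\|_F\le\sqrt{3t}\,A^{1/4}\lambda\sqrt{r/m}. \tag{8}$$

*Scores on $S$.* Fix a test, and suppose that the $s$-th member of $S$ in its ranking has rank $t$. If $t\le m$, let $T$ be the set of the top $t$ points. Then
$$s\lambda/k\le u'^\top M_Tu'\le\beta'\|M_T\|_F.$$
By (8), this implies
$$t^{-1/2}\le\sqrt3\,A^{1/4}\beta'\,\frac ks\sqrt{\frac rm}.$$
This inequality also holds when $t>m$, because $\beta'\sqrt r\ge1$ and $s\le k$. Sum over $s$, and use $\sqrt{n/m}=\lambda/m$ and (7). The non-exceptional points of $S$ have total score at most
$$\sqrt3\,A^{3/4}\log(ek)\,\beta'\lambda\,\frac{k\sqrt r}m\le\Psi. \tag{9}$$

*Exceptional points.* For $j\in S$, put $x_j=w_j\langle u,X_j\rangle/\sqrt\Lambda$. Then $\sum_j x_j^2\le1$ and $\sum_j x_jX_j=\sqrt\Lambda\,u$. By (9) and Cauchy–Schwarz, every remaining test satisfies
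$$\sum_{j\in S}|x_j||PX_j|\le\big(\sqrt\Psi+qR\|x\|_\infty\big)\|P\|_F.$$
Choose $a\in S$ with $|x_a|=\|x\|_\infty$, and take $P=X_a^\top$. This gives
$$\Lambda\|x\|_\infty\le\sqrt\Lambda\,|\langle u,X_a\rangle|\le R\sqrt\Psi+qR^2\|x\|_\infty.$$
Since $\Lambda\ge2qR^2$, it follows that $qR\|x\|_\infty\le\sqrt\Psi$. So for every remaining test, and trivially for $P=0$,
$$\sum_{j\in S}|x_j||PX_j|\le2\sqrt\Psi\,\|P\|_F. \tag{10}$$

*Conclusion.* For $M\in\mathcal M_i$, apply (10) first to the tests $X_a^\top M$ and then to $M$:
$$\Lambda\,u^\top Mu\le\sum_{a,j\in S}|x_a||x_j||X_a^\top MX_j|\le2\sqrt\Psi\sum_{a\in S}|x_a||MX_a|\le4\Psi\|M\|_F.$$
Thus $u^\top Mu/\|M\|_F\le\Psi/\lambda$.

The first two inequalities in this display also hold for $M=I$. They give $\Lambda\le2R\sqrt{k\Psi}$. Therefore
$$\frac\Psi\lambda\ge\frac{\lambda}{kR^2}=\frac m{kr}\ge r^{-1/2}.$$
Together, these bounds show that $\beta_i(u)\le\Psi/\lambda$. ∎

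### Accuracy

Since $m\ge\max\{r,k\}$, Corollary 8 applies to each batch. With probability at least $1-11h2^{-k}\ge1-\delta$, the conclusion of Lemma 9 holds, and so does that of Corollary 8 for every batch, with exceptional sets $O_i$.

For any feasible weights, put
$$E_i=\sum_{j\in W_i\cap O_i}w_jX_jX_j^\top.$$
The matrix $H_i-E_i$ omits total weight at most $5m+2k\le7m$ from batch $i$. All its points satisfy $|X_j|^2\le\lambda$. By (5) and (6), for an absolute constant $C_0$,
$$\|H_i-E_i-nG\|\le C_0\lambda. \tag{11}$$

The weights $\mathbf 1\{j\notin O_i\}$ are feasible, so the optimum of the semidefinite program is at most $2C_0\lambda$. For the computed weights, (11) therefore gives
$$\|E_i-E_{i+1}\|\le(4C_0+1)\lambda.$$

Let $C_1=4C_0+2$, and suppose that $\Lambda_h:=\|E_h\|\ge(2q+hC_1)\lambda$. Let $u_h$ be a top unit eigenvector of $E_h$. For $i=h-1,\dots,1$, define
$$S_i=\{j\in W_i\cap O_i:\langle u_{i+1},X_j\rangle^2\ge\lambda/k\}.$$
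Let $\Lambda_i$ be the top eigenvalue of $\sum_{j\in S_i}w_jX_jX_j^\top$, with unit eigenvector $u_i$.

We have $u_{i+1}^\top E_{i+1}u_{i+1}\ge\Lambda_{i+1}$. The points outside $S_i$ contribute at most $\lambda$ to $u_{i+1}^\top E_iu_{i+1}$. Hence, by induction,
$$\Lambda_i\ge\Lambda_{i+1}-C_1\lambda\ge2q\lambda.$$
Lemma 10 now applies at every stage and gives
$$1\ge\beta_h(u_h)\ge A^{h-1}r^{-1/2}\ge m^{1/2-1/h}>1.$$
This is a contradiction. So $\|E_h\|<(2q+hC_1)\lambda$, and (11) yields
$$\|H_h/n-G\|\le(2q+hC_1+C_0)\sqrt{m/n}.$$
This proves Theorem 2. ∎

## 5. Proof of Theorem 1

We use the first half of the sample to define a small family of upper bounds $H_F\succeq G$. We then use Theorem 2 on the second half to find a member of the family that is comparable to $G$.

Put $k=\lceil\log_2(32/\delta)\rceil$ and $N=\lceil C_*(d+k\sqrt d)\rceil$, where $C_*$ is a large absolute constant. By the assumption on $n$, the first half contains $N$ disjoint blocks of size $b=\lceil\kappa\rceil$. Using independent fair signs $\epsilon_j$, form
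$$Y_a=b^{-1/2}\sum_{j\in\text{block }a}\epsilon_jX_j,\qquad a=1,\dots,N.$$
These vectors are i.i.d. with Gram matrix $G$. They satisfy (K) with constant $3+\kappa/b\le4$.

All observations lie almost surely in the range of $G$, and by (P1) below the $Y_a$ span that range. The algorithm works in their span. We may therefore assume that $G$ is invertible, with $d$ an upper bound on the dimension.

### Step 1: trimming

This step is invariant under invertible linear maps, so we analyze it in coordinates where $G=I$. With probability at least $1-14\cdot2^{-k}\ge1-\delta/2$, the following hold.

- **(P1)** For all unit $u$, $\sum_a\min\{|\langle Y_a,u\rangle|,1\}\ge N/20$.
- **(P2)** At most $N/40$ indices have $|Y_a|>20\sqrt d$.
- **(P3)** There is a set $O'$ with $|O'|\le k$ such that $\sum_{a\notin O'}|\langle Y_a,u\rangle|\le8N$ for all unit $u$.
- **(P4)** There is a set $O$ with $|O|\le k$ such that, for every nonempty $J\subset[N]$,
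$$\sum_{a\in J\setminus O}Y_aY_a^\top\preceq C\Big(N+\max_{a\in J}|Y_a|^2\Big)I.$$

To verify these, let $\phi$ be $1$-Lipschitz with $\phi(0)=0$. Symmetrization and contraction give
$$\mathbb E\sup_{|u|=1}\Big|\sum_a\big(\phi(\langle Y_a,u\rangle)-\mathbb E\phi(\langle Y_a,u\rangle)\big)\Big|\le4\sqrt{Nd}.$$
By the Paley–Zygmund inequality, $\mathbb P(|\langle Y_a,u\rangle|\ge1/2)\ge9/64$. By bounded differences, the infimum of the sum in (P1) is thus at least $N/16-4\sqrt{Nd}-\sqrt{Nk}\ge N/20$, except with probability $e^{-2k}$.

Markov's and Hoeffding's inequalities give (P2), except with probability $e^{-k}$. For (P3), the last display and Markov's inequality show that $\sup_{|u|=1}\sum_a|\langle Y_a,u\rangle|\le4N$ with probability at least $1/2$. Now apply Talagrand's two-point inequality. Finally, (P4) is (6) for the vectors $Y_a/\sqrt2$, with $m=N$.

The trimming uses an $\ell_1/\ell_\infty$ linear program, as in [14]. Put $\tau=800\sqrt d/N$, so that $k\tau\le1/2$. Start with $J=[N]$. As long as there are $a\in J$ and $u$ with
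$$|\langle Y_a,u\rangle|>\tau\sum_{c\in J}|\langle Y_c,u\rangle|,$$
delete $a$ from $J$.

While at most $N/40$ points have been deleted, (P1) shows that the next deleted point has $|Y_a|>\tau N/40=20\sqrt d$. By (P2), at most $N/40$ points are ever deleted.

At termination, (P3) gives, for every unit $u$,
$$\sum_{a\in J}|\langle Y_a,u\rangle|\le8N+k\tau\sum_{a\in J}|\langle Y_a,u\rangle|.$$
This sum is therefore at most $16N$, and every survivor has $|Y_a|\le16\tau N=12800\sqrt d$.

For $F\subset J$ with $|F|\le4k$, define
$$H_F=\frac{6400}N\sum_{a\in J\setminus F}Y_aY_a^\top.$$
Since $4k\le N/80$, (P1) gives $\sum_{a\in J\setminus F}|\langle Y_a,u\rangle|\ge N/80$ for all unit $u$. Apply Cauchy–Schwarz to this bound, and apply (P4) to $J$. In the original coordinates, we obtain
$$H_F\succeq G,\qquad\frac{6400}N\sum_{a\in J\setminus O}Y_aY_a^\top\preceq C_2G, \tag{12}$$
where $C_2$ is an absolute constant.

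### Step 2: choosing $F$

Condition on the first half and the signs, and assume (12). For each $F$, the vector $H_F^{-1/2}X$ satisfies $M_4(\kappa^{1/4},d)$. Apply Theorem 2 to the transformed second half, with parameter $\varepsilon/2$ and failure probability
$$\delta'=\frac{\delta}{2(N+1)^{4k}}.$$
Let $\widehat G_F\succeq0$ be the result, transformed back to the original coordinates.

There are at most $(N+1)^{4k}$ sets $F$, and $\log(e/\delta')\le C\ell\log(e\ell d)$. Passing from $\varepsilon/2$ to $\varepsilon$ absorbs this logarithm. So with probability at least $1-\delta/2$, simultaneously for all $F$,
$$-\eta H_F\preceq\widehat G_F-G\preceq\eta H_F,\qquad\eta=C'_\varepsilon\sqrt{\kappa D/n}. \tag{13}$$
The assumption on $n$ ensures that $\eta\le1/(8C_2)$.

The algorithm computes only a few of the matrices $\widehat G_F$. It selects them by a filter in the style of [15]. Start with $F=\emptyset$ and with zero *charge* on every index of $J$. Repeat the following at most $4k+1$ times.

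- If $\widehat G_F\succeq H_F/(4C_2)$, output $\widehat G_F$ and stop.
- Otherwise, choose $u$ with $u^\top\widehat G_Fu<u^\top H_Fu/(4C_2)$. Distribute one unit of charge over $J\setminus F$, in proportion to $\langle Y_a,u\rangle^2$. Move into $F$ every index whose accumulated charge is at least $1$.

If any step is undefined, or the loop ends without output, return $0$. We show that neither happens when (12) and (13) hold.

In an unsuccessful round, (13) gives $u^\top Gu\le3u^\top H_Fu/(8C_2)$. By (12), at least $5/8$ of the new charge goes to $O$. No index ever holds charge $2$ or more. So after $t$ unsuccessful rounds, $5t/8\le2k$ and $|F|\le t$. By induction, $|F|\le4k$ throughout, and the loop produces an output.

At that point, (13) gives $G\succeq H_F/(8C_2)$. Substituting this into (13) bounds the relative error by $8C_2\eta$. This proves Theorem 1. ∎

## 6. Proof of Theorem 4

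The testing problem is a noisy version of the planted sparse vector problem of Mao and Wein [16], which is also used in [9]. A change of measure connects it to uncontaminated samples.

Put $\zeta=d^{-1/2+\varepsilon/3}$. Let $\xi$ take the values $\pm\zeta^{-1/2}$ with probability $\zeta/2$ each, and the value $0$ otherwise. Let $g$ be an independent standard normal. For a unit vector $v$, let $Q_v$ be the law with coordinate $(g+\xi)/\sqrt2$ along $v$ and independent standard normal coordinates on $v^\perp$. Define $\mathbb P_1=\mathbb E_vQ_v^{\otimes n}$, with $v$ uniform on the sphere.

**Part 1.** Define $Q'_v$ in the same way and with the same values $\pm\zeta^{-1/2}$, but with $\mathbb P(\xi\ne0)=\zeta^2$. Its coordinate along $v$ has variance $(1+\zeta)/2$ and kurtosis $(4+6\zeta)/(1+\zeta)^2\le4$. The coordinates are independent and centered, so $Q'_v$ satisfies (K) with $\kappa=4$.

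For large $d$, the event $\mathcal F=\{\lambda_{\min}(\widehat G)\ge0.8\}$ therefore has probability at most $\delta$ under $(Q'_v)^{\otimes n}$.

Let $Z$ be the number of observations with $\xi\ne0$. On the space that includes the variables $\xi$, the likelihood ratio of the $Q_v$ experiment to the $Q'_v$ experiment is at most $\zeta^{-Z}$. Hence
$$Q_v^{\otimes n}(\mathcal F)\le Q_v^{\otimes n}(Z>2n\zeta)+\zeta^{-2n\zeta}\delta=o(1),$$
because $n\zeta\sim d^{1/2+2\varepsilon/3}$. On the other hand, $\mathbb P_0(\mathcal F)\ge1-\delta$.

**Part 2.** Let $h_j(x)=\mathbb E(x+\mathrm ig)^j/\sqrt{j!}$ be the orthonormal Hermite polynomials. The density of $Q_v$ relative to $N(0,I)$ is $\sum_jc_jh_j(\langle x,v\rangle)$, where $c_j=2^{-j/2}\mathbb Eh_j(\xi)$. We have $c_0=1$, while $c_j=0$ for $j=2$ and for odd $j$.

For even $j$, the inequalities $1\le\mathbb Eg^j\le\sqrt{j!}$ give $|h_j(0)|\le1$, and also $|h_j(x)|\le(2|x|)^j$ for $|x|\ge1$. It follows that
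$$c_j^2\le4\zeta^2(2/\zeta)^j\qquad(j\ge4).$$

For a standard normal $x$ and unit vectors $v,v'$,
$$\mathbb E\,h_j(\langle x,v\rangle)h_{j'}(\langle x,v'\rangle)=\mathbf 1\{j=j'\}\langle v,v'\rangle^j.$$
Consider the projection of $d\mathbb P_1/d\mathbb P_0-1$ onto polynomials of degree at most $d^{\varepsilon/7}$. With $v,v'$ independent and uniform, its squared $L^2(\mathbb P_0)$ norm is
$$\sum_{\substack{4\le t\le d^{\varepsilon/7}\\ t\text{ even}}}\mathbb E\langle v,v'\rangle^t\sum_{j_1+\dots+j_n=t}\ \prod_ic_{j_i}^2.$$

A nonzero product has $s\le t/4$ nonzero indices $j_i$. Their positions can be chosen in at most $n^s$ ways, and $t$ has at most $2^t$ compositions. Since $n\zeta^2\ge1$, the inner sum is at most $(4/\zeta)^t(4n\zeta^2)^{t/4}$. Also $\mathbb E\langle v,v'\rangle^t\le(t/d)^{t/2}$. The squared norm is therefore at most
$$\sum_{4\le t\le d^{\varepsilon/7}}\Big(\frac{32t\sqrt n}{d\zeta}\Big)^{t/2}=o(1),$$
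because $d\zeta/\sqrt n\sim d^{\varepsilon/6}$. Cauchy–Schwarz completes the proof. ∎
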